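\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{addendum}[theorem]{Addendum}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\exc}{exc}

\title{Multiple tangents to plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $2\le k<d$, we find the order of magnitude of the maximal number of
lines that meet a complex plane curve of degree~$d$ at $k$ fewer points than
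expected. The answer is $d^4/k^3$. In particular, a smooth curve has
$O(d^4/k^3)$ lines tangent to it at $k$ points, whereas the Pl\"ucker formulas
give only $O(d^4/k^2)$.
\end{abstract}

\maketitle

\section{Introduction}\label{S.intro}

We work over~$\C$. Curves are reduced, but they may be reducible.

\subsection{The tangent counting problem}\label{s.problem}
How many lines can be tangent to a plane curve~$B$ of degree~$d$ at $k$ points?
For $k=2$, the question goes back to Pl\"ucker: a generic curve has
$\frac12d(d-2)(d^2-9)$ bitangents, e.g., $28$ if $d=4$. For $k\ge3$, a generic
curve has no such lines, and the problem is extremal rather than enumerative.
The first case, $(d,k)=(6,3)$, was settled by A.~Degtyarev~\cite{Degtyarev} by
means of $K3$-surfaces: a smooth sextic has at most $72$ tritangents.

For arbitrary $d$ and~$k$, the classical approach is duality. A $k$-fold tangent
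is a point of multiplicity at least~$k$ of the dual curve, whose degree is at
most $d(d-1)$. Hence, the genus formula bounds the number of such lines by
$O(d^4/k^2)$. The inequalities of Bogomolov--Miyaoka--Yau type, see
F.~Hirzebruch~\cite{Hirzebruch} and A.~Langer~\cite{Langer}, are also quadratic
in the multiplicities. To our knowledge, no estimate of smaller order was known,
even for smooth curves.

The situation is different if tangency is replaced with passing through a node.
Then the problem is governed by the theorem of E.~Szemer\'edi and
W.~Trotter~\cite{ST}, extended to~$\C$ by C.~T\'oth~\cite{Toth} and
J.~Zahl~\cite{Zahl} (see M.~Lewko~\cite{Lewko} for a recent algebraic proof).
Since there are fewer than $d^2$ nodes, only $O(d^4/k^3)$ lines contain $k$ of
them. Incidence theorems have also been obtained for curves, see, e.g.,
\cite{MW,SZ}; the closest to our subject is the bound on tangencies due to
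J.~Ellenberg, J.~Solymosi, and J.~Zahl~\cite{ESZ}. However, these results concern
many curves of \emph{bounded} degree, and they do not cover the tangents to a
single curve of large degree.

In this paper, we show that the cubic decay in~$k$ holds for tangents as well,
and for any mixture of tangencies, inflections, and singular points.

\subsection{Common notation}\label{s.notation}
Given a curve $C\subset\PP^2$, we use the following notation:
\begin{itemize}
\item $\nu\colon\tilde C\to C$ is the normalization; the points of~$\tilde C$
are called \emph{branches};
\item $\gamma\colon\tilde C\to\check\PP^2$ is the Gauss map, sending a branch to
its tangent line;
\item the \emph{class} of~$C$ is $\deg\gamma^*\cO(1)$ (a line has class~$0$);
\item $m_x$, $b_x$, and~$\tau_x$ are the multiplicity, the number of branches, and
the number of distinct tangents of~$C$ at a point~$x$.
\end{itemize}
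We write $f\lesssim g$ or $f=O(g)$ if $f\le\mathrm{const}\cdot g$. Unless stated
otherwise, the constant is absolute.

\subsection{Principal results}\label{s.results}
Let $B$ be a curve of degree~$d$. A generic line through a point of~$B$ of
multiplicity~$m$ meets~$B$ at $d-m+1$ distinct points. Accordingly, we define
the \emph{defect} of a line $\ell\not\subset B$ as
\[
\delta(\ell):=\Bigl(d-\max_{x\in\ell}m_x+1\Bigr)-|\ell\cap B|.
\]
If $B$ is smooth, then $\delta(\ell)=d-|\ell\cap B|$. Thus, a simple tangent has
defect~$1$, and bitangents and inflectional tangents have defect~$2$. Denote by
$M(d,k)$ the maximal number of lines of defect at least~$k$ that a curve of
degree~$d$ can have.

\begin{theorem}[see \S\ref{proof.main} and \S\ref{proof.sharp}]\label{th.main}
For all integers $2\le k<d$, one has
\[
\frac{d^4}{k^3}\lesssim M(d,k)\lesssim\frac{d^4}{k^3}.
\]
The lower bound is attained by irreducible curves with at worst nodes.
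\end{theorem}

\begin{corollary}\label{cor.smooth}
Let $B\subset\PP^2$ be a smooth curve of degree~$d$, and let $k\ge2$. Then
$O(d^4/k^3)$ lines meet~$B$ at no more than $d-k$ points. In particular, $B$ has
$O(d^4/k^3)$ lines tangent to it at $k$ or more points.
\end{corollary}

For example, for a fixed $0<\varepsilon<1$, the maximal number of lines meeting a
smooth curve at no more than $(1-\varepsilon)d$ points is linear in~$d$. The
classical bound for this number is quadratic.

\begin{remark}
Within the class of smooth curves, the order in Corollary~\ref{cor.smooth} is
optimal for $k=2$ (Pl\"ucker) and for $k\ge\varepsilon d$ (the Fermat curves). We do
not know whether it is optimal in between, where our examples have nodes. No
attempt is made to optimize the constants.
\end{remark}

\subsection{Tangents and the class}\label{s.class}
For a line $\ell\not\subset B$, let $t(\ell)$ be the number of branches of~$B$
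tangent to~$\ell$. The essential part of Theorem~\ref{th.main} is the following
finer statement.

\begin{theorem}[see \S\ref{proof.class}]\label{th.class}
Let $B$ be a curve of degree~$d$ and class~$d^*$, and let $k\ge2$. Then
\[
\bigl|\{\ell\not\subset B\mid t(\ell)\ge k\}\bigr|
 \lesssim\frac{(d^*)^2}{k^3}+\frac{d^*}k+d.
\]
\end{theorem}

If $k$ is large, the lines can be replaced with conics, cubics, etc., and the
order of the bound does not change.

\begin{addendum}[see \S\ref{proof.ad}]\label{ad.curves}
For each $q\ge1$, there is a constant~$K_q$ with the following property. If $B$
is a smooth curve of degree~$d$ and $k^3>K_qd^2$, then at most $K_qd^4/k^3$
irreducible curves $\Gamma\ne B$ of degree at most~$q$ are tangent to~$B$ at $k$
or more points.
\end{addendum}

Here, $\Gamma$ is \emph{tangent} to~$B$ at~$x$ if one of its branches at~$x$ has
the same tangent as~$B$.

\subsection{Contents of the paper}
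In \S\ref{S.prelim}, we recall the Pl\"ucker relations and state the two
external results that we need: the complex Szemer\'edi--Trotter theorem and the
Bogomolov inequality for logarithmic Higgs bundles. In \S\ref{S.bundle}, we
assign to a plane curve a Higgs bundle whose second Chern character detects the
multiple points and the self-tangencies of the curve. In \S\ref{S.webs}, we
relate the instability of this bundle to webs and obtain our main tool,
Proposition~\ref{prop.excess}. The statements of the introduction are proved in
\S\ref{S.proofs}.

\section{Preliminaries}\label{S.prelim}

Most of this section is well known. The statement to be used later on is
Corollary~\ref{cor.Bogomolov}, which combines the Bogomolov inequality with the
Hodge index theorem and applies to unstable bundles.

\subsection{Dual curves}\label{s.dual}
We refer to~\cite[Chapter~7]{Wall} for the following facts. Let $B$ be a curve of
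degree~$d$ and class~$d^*$. Intersecting~$B$ with a generic polar, one has
\begin{equation}\label{eq.polar}
d^*+\sum_{x\in B}m_x(m_x-1)\le d(d-1).
\end{equation}
Assume that $B$ has no linear components. Then $\gamma$ is the normalization of
the \emph{dual curve} $B^*\subset\check\PP^2$, which has degree~$d^*$ and
class~$d$. If a branch~$b$ of multiplicity~$m_b$ meets its tangent with
multiplicity $m_b+m_b^*$, then $m_b^*$ is the multiplicity of~$b$ as a branch
of~$B^*$. The Riemann--Hurwitz formula for a generic projection of~$B^*$ yields
\begin{equation}\label{eq.flex}
\sum_{b\in\tilde B}(m_b^*-1)=2d^*-d+\deg K_{\tilde B}\le3d^2.
\end{equation}

\subsection{Rich lines}
The next theorem is needed only for singular curves.

\begin{theorem}[see \cite{ST,Toth,Zahl}]\label{th.ST}
Given $s$ points in the complex projective plane and a real number $r\ge2$,
there are $O(s^2/r^3+s/r)$ lines containing at least~$r$ of these points.
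\end{theorem}

\subsection{Higgs bundles}\label{s.Higgs}
Let $Y$ be a smooth projective surface and $\Sigma\subset Y$ a simple normal
crossing divisor. Denote by $T_Y(-\log\Sigma)$ the sheaf of vector fields
tangent to~$\Sigma$. A \emph{Higgs sheaf} on $(Y,\Sigma)$ is a torsion free
coherent sheaf~$V$ with an $\cO_Y$-linear action of $T_Y(-\log\Sigma)$ by
commuting endomorphisms. It is a \emph{Higgs bundle} if $V$ is locally free.
The dual of a Higgs sheaf is a Higgs sheaf, and a \emph{Higgs subsheaf} is a
subsheaf invariant under the action.

Given a class~$A$, the \emph{$A$-slope} of~$V$ is $c_1(V)\cdot A/\rank V$. A
Higgs sheaf is \emph{$A$-stable} if all its nonzero Higgs subsheaves of smaller
rank have smaller $A$-slope.

\begin{theorem}[T.~Mochizuki {\cite[Theorem~6.5]{Mochizuki}}]\label{th.Bogomolov}
If $A$ is ample and $V$ is an $A$-stable Higgs bundle on $(Y,\Sigma)$, then
$2\ch_2V\le c_1(V)^2/\rank V$.
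\end{theorem}

This is the case of the cited theorem where the parabolic structure is trivial.
For $\Sigma=\varnothing$, it is due to C.~Simpson~\cite{Simpson}.

\begin{corollary}\label{cor.Bogomolov}
Let $h$ be a nef class with $h^2=1$, and let $V$ be a Higgs bundle on
$(Y,\Sigma)$. Assume that the $h$-slopes of the nonzero Higgs subsheaves of~$V$
and~$V^*$ do not exceed $\alpha$ and~$\beta$, respectively. Then
\[
2\ch_2V\le(\alpha-\beta)\,c_1(V)\cdot h+\alpha\beta\rank V.
\]
\end{corollary}

\begin{proof}
Fix an ample class~$A$ and let $A_\varepsilon:=h+\varepsilon A$, where
$\varepsilon>0$ is rational. Refine the Harder--Narasimhan filtration of the Higgs
bundle~$V$ to one with $A_\varepsilon$-stable quotients~$V_j$. Let $r_j$ be their
ranks and $\mu_j$ their $A_\varepsilon$-slopes. The $A$-slopes of all subsheaves
of~$V$ and~$V^*$ are bounded from above. Hence,
\[
-\beta-o(1)\le\mu_j\le\alpha+o(1),\qquad\text{and so}\qquad
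\mu_j^2\le(\alpha-\beta)\mu_j+\alpha\beta+o(1)
\]
as $\varepsilon\to0$. The double dual $V_j^{**}$ is a stable Higgs bundle with the
same~$c_1$, and $\ch_2V_j\le\ch_2V_j^{**}$. By Theorem~\ref{th.Bogomolov} and
the Hodge index theorem,
\[
2\ch_2V_j\le c_1(V_j)^2/r_j\le r_j\mu_j^2/A_\varepsilon^2.
\]
Summing over~$j$ and letting $\varepsilon\to0$, we obtain the statement.
\end{proof}

\subsection{Binary forms}
The following lemma is classical; we include a proof.

\begin{lemma}\label{lem.binary}
Let $K$ be a field, $I\subset K[X,Y]$ a homogeneous ideal, and $w_i$ the
codimension of~$I_i$ in $K[X,Y]_i$. If $I_i\ne0$, then $w_{i+1}\le w_i$. If, in
addition, $w_{i+1}=w_i=:u$, then $I_i=G\cdot K[X,Y]_{i-u}$ for a form~$G$ of
degree~$u$.
\end{lemma}

\begin{proof}
Let $s:=\dim I_i$, and let $G$ be the greatest common divisor of~$I_i$. The
kernel of the evaluation map $I_i\otimes\cO_{\PP^1}\to\cO_{\PP^1}(i)$ is a sum of
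$s-1$ line bundles $\cO(-a_j)$, where $a_j\ge1$ and $\sum a_j=i-\deg G$.
Therefore,
\[
\dim I_{i+1}\ge\dim(XI_i+YI_i)=2s-|\{j\mid a_j=1\}|\ge s+1,
\]
i.e., $w_{i+1}\le w_i$. In the case of equality, all $a_j=1$. Then
$s=i-\deg G+1$, which means that $I_i$ consists of all multiples of~$G$.
\end{proof}

\section{The Higgs bundle of a plane curve}\label{S.bundle}

In this section, we fix a curve $C\subset\PP^2$ of degree~$D$ and class~$c$ and
an integer $n\ge1$. Our goal is to estimate the following invariant.

\begin{definition}\label{def.excess}
For an integer $r\ge1$, the \emph{$r$-excess} of~$C$ is
\[
\exc_rC:=\sum_{x\in C}\bigl(b_x-\min\{r,\tau_x\}\bigr).
\]
\end{definition}

The terms are nonnegative. A point contributes if it has more than $r$ branches
or if two of its branches have a common tangent.

\subsection{Idea of the proof}\label{s.idea}
The Higgs bundle $\cO\oplus T$ is the one used in~\cite{Simpson} to prove the
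Miyaoka--Yau inequality. Modifying~$T$ in the direction normal to a curve, one
arrives at logarithmic and orbifold versions of that inequality,
cf.~\cite{Langer,Miyaoka}. We first pass to the $n$-th symmetric power, of rank
about $n^2/2$, and then modify only one direction, the $n$-th power of the
normal. The degree drops by~$D$, while $2\ch_2$ gains $\exc_{n+1}C$ and loses
$O(nc)$. If the result were stable, Theorem~\ref{th.Bogomolov} would bound the
excess by $O(D^2/n^2+nc)$. The unstable case is treated in \S\ref{S.webs}.

\subsection{The construction}\label{s.construction}
Let $\cT:=T_{\PP^2}(-1)$ and consider the bundle
\[
E:=S^n(\cO(-1)\oplus\cT)=\bigoplus_{i=0}^nE_i,\qquad E_i:=(S^i\cT)(i-n).
\]
By the Euler sequence, $E$ has the Chern character of a trivial bundle. The
multiplication maps $E_i\otimes T_{\PP^2}\to E_{i+1}$, with $E_{n+1}:=0$, make it a
Higgs bundle. The quotient of $\nu^*\cT$ by the tangent direction is the line
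bundle $\cN:=\gamma^*\cO(1)$ of degree~$c$ on~$\tilde C$. Thus, there is a surjection
$\nu^*E_n\to\cN^n$; the image of a section under this map is called its
\emph{value}.

Let $\sigma\colon Y\to\PP^2$ be a composition of blow-ups, with the reduced
exceptional divisor~$\Delta$. The map~$\nu$ lifts to~$Y$. Introduce
\begin{itemize}
\item the image $L_Y\subset\sigma^*E_n$ of
$\sigma^*E_{n-1}\otimes T_Y(-\log\Delta)$, and
\item the invertible subsheaf $M_Y\subset\cN^n$ generated by the values of the
local sections of~$L_Y$.
\end{itemize}
A locally free sheaf~$F$ is called \emph{admissible} if
$L_Y\subset F\subset\sigma^*E_n$ and the values of all its local sections lie
in~$M_Y$. For $Y=\PP^2$, we have $M_Y=\cN^n$, and $F=E_n$ is admissible. In general,
$F=\sigma^*E_n$ away from~$\Delta$.

\begin{lemma}\label{lem.blowup}
Let $F$ be an admissible sheaf on~$Y$ and $\varphi\colon Y'\to Y$ the blow-up of a
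point~$x$. Then $M_{Y'}\subset M_Y$; denote by~$l_x$ the length of the quotient.
There is an admissible sheaf~$F'$ on~$Y'$ such that
\[
2\ch_2F'=2\ch_2F-\rho_x,\qquad \rho_x\le l_x.
\]
If $x\notin\Delta$ is a point of~$C$, then $l_x-\rho_x\ge b_x-\min\{n+1,\tau_x\}$.
\end{lemma}

\begin{proof}
Let $Z:=\varphi^{-1}(x)$, and let $\Delta'$ be the reduced exceptional divisor
of~$\sigma\varphi$. We claim that, near~$Z$, the sheaf $T_{Y'}(-\log\Delta')$ is
generated by the lifts of the sections of $T_Y(-\log\Delta)$ that vanish at~$x$ as
ordinary vector fields. All these lifts are tangent to~$\Delta'$. Choose
coordinates $(y,z)$ at~$x$ so that $\Delta\subset\{yz=0\}$. In the chart $(y,w)$,
$w=z/y$, the fields
\[
y\partial_y+z\partial_z,\qquad z\partial_z,\qquad y\partial_z
\]
lift to $y\partial_y$, $w\partial_w$, and~$\partial_w$. If $\Delta$ contains
$\{z=0\}$, we take the first two; otherwise, we take the first and the third. The
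other chart is similar.

Thus, $L_{Y'}$ is generated by the pull-backs of certain sections of~$L_Y$, and it
contains the pull-backs of all sections of $\mathfrak m_xL_Y$. Hence,
$\mathfrak m_xM_Y\subset M_{Y'}\subset M_Y$, and taking values defines a linear map
\[
F/\mathfrak m_xF\to M_Y/M_{Y'}.
\]
Let $Q$ be its image and $\rho_x:=\dim Q\le l_x$, and put
\[
F':=\ker(\varphi^*F\to Q\otimes\cO_Z).
\]
This sheaf is locally free. It is generated by the pull-backs of the sections
of~$F$ whose values lie in~$M_{Y'}$, and these include the above generators
of~$L_{Y'}$. Therefore, $F'$ is admissible. The formula for $\ch_2F'$ follows from
$2\ch_2\cO_Z=-Z^2=1$.

If $x\notin\Delta$, then $M_{Y'}=\mathfrak m_xM_Y$, so that $l_x=m_x$. The
projection of $M_Y/M_{Y'}$ to the sum of the fibers of~$\cN^n$ at the $b_x$
branches has kernel of dimension $m_x-b_x$. The image of~$Q$ under this projection
has dimension at most $\min\{n+1,\tau_x\}$, because $\rank F=n+1$ and branches
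with a common tangent define proportional functionals on~$E_n$ at~$x$. Thus,
$\rho_x\le m_x-b_x+\min\{n+1,\tau_x\}$.
\end{proof}

Now, choose $\sigma\colon Y\to\PP^2$ so that the strict transform of~$C$ is smooth
and its sum with~$\Delta$ is a simple normal crossing divisor. We identify the
strict transform with~$\tilde C$ and let $\Sigma:=\Delta+\tilde C$. Starting
from~$E_n$ and using Lemma~\ref{lem.blowup} at each step, we obtain an admissible
sheaf~$F$ on~$Y$. Define
\[
V(C):=\bigoplus_{i=0}^nV_i,\qquad
V_i:=\sigma^*E_i\ \text{ for $i<n$},\qquad
V_n:=\ker(F\to M_Y).
\]
Since $F\to M_Y$ is a surjection onto a line bundle on a smooth curve, $V_n$ is
locally free. A vector field tangent to~$\Sigma$ maps $V_{n-1}$ to sections of
$L_Y\subset F$ with zero value. Hence, $V(C)\subset\sigma^*E$ is a Higgs bundle on
$(Y,\Sigma)$.

From now on, all degrees and slopes refer to the pull-back~$h$ of the class of a
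line.

\subsection{The numerical invariants}

\begin{proposition}\label{prop.ch}
The bundle $V:=V(C)$ has rank $\binom{n+2}2$ and degree~$-D$, and all its nonzero
subsheaves have slope at most~$n$. Furthermore,
\[
2\ch_2V\ge\exc_{n+1}C-2nc.
\]
\end{proposition}

\begin{proof}
The rank and the degree are clear. The restriction of~$E_i$ to a line is a sum of
line bundles of degree at most $2i-n\le n$, which gives us the bound on the slopes.

Let $l:=\sum l_x$ and $\rho:=\sum\rho_x$, the sums running over all centers of the
blow-ups. We compute $\deg M_Y$ in two ways. First, $\deg M_Y=nc-l$. Second, since
$\tilde C$ is transversal to~$\Delta$, the sheaf $T_Y(-\log\Delta)$ maps onto the
normal bundle of~$\tilde C$ in~$Y$; hence,
\[
M_Y\cong\cN^{n-1}\otimes\nu^*\cO(-1)\otimes\cO_{\tilde C}(\tilde C),\qquad
\deg M_Y=(n-1)c-D+\tilde C^2.
\]
It follows that $\tilde C^2=D+c-l$. Regarding $M_Y$ as a sheaf on~$Y$, we have
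\[
2\ch_2M_Y=2\deg M_Y-\tilde C^2=(2n-1)c-D-l.
\]
Since $\ch_2E=0$, we arrive at
\[
2\ch_2V=-\rho-2\ch_2M_Y=(l-\rho)+D-(2n-1)c.
\]
Each singular point of~$C$ is a center, and $l-\rho\ge\exc_{n+1}C$ by
Lemma~\ref{lem.blowup}.
\end{proof}

\section{Webs}\label{S.webs}

In this section, we show that $V(C)$ is close to being semistable unless a part
of~$C$ satisfies a first order differential equation of small degree. For such a
part, the excess is estimated directly. The use of symmetric differentials to
constrain curves on a surface goes back to F.~Bogomolov~\cite{Bogomolov}.

\subsection{Curves tangent to a web}\label{s.webs}
Let $\Phi\subset\PP^2\times\check\PP^2$ be the variety of flags $x\in\ell$. A
section of $(S^u\cT)(e)$ is the same as a section of $\cO_\Phi(e,u)$, and the
relative cotangent bundle of $\Phi\to\PP^2$ is $\cO_\Phi(1,-2)$. The normalization
of a curve~$C$ maps to~$\Phi$ \emph{via} $(\nu,\gamma)$.

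\begin{definition}
A \emph{web} of bidegree $(e,u)$, $u\ge0$, is a section~$G$ of $(S^u\cT)(e)$ with
finitely many zeros in~$\PP^2$. A component of~$C$ is \emph{tangent} to~$G$ if $G$
vanishes on its lift to~$\Phi$. We denote by~$C_G$ the union of the components
tangent to~$G$ and by~$C^G$ the union of the others.
\end{definition}

The product of two webs is a web, the bidegrees add up, and
$C_{GG'}=C_G\cup C_{G'}$. The next lemma is proved by differentiating with respect
to the slope, an argument that we adapt from~\cite{ESZ}.

\begin{lemma}\label{lem.web}
Let $C$ be a curve of degree~$D$ and class~$c$, and let $G$ be a web of bidegree
$(e,u)$. Then, for each $r\ge1$,
\[
\exc_{r+u}C\le\exc_rC^G+(e+u)D+uc.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be a component of~$\tilde C$, and let $a$ be the order of vanishing
of~$G$ along the fiber of $\Phi\to\PP^2$ at the image of a generic point
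of~$\Gamma$. Then $0\le a\le u$, and $a=0$ if and only if $\Gamma$ belongs to~$C^G$.
The $a$-th derivative of~$G$ along the fibers is a well-defined nonzero section of
the pull-back of $\cO_\Phi(e+a,u-2a)$ to~$\Gamma$. Call its zeros \emph{special}
branches. Altogether, $C$ has at most $(e+u)D+uc$ special branches.

Consider two non-special branches with the same image $z\in\Phi$. They have the
same value of~$a$, namely, the order of~$G$ along the fiber at~$z$. We claim that
they coincide if $a\ge1$. Use local coordinates $(x,y,p)$ at~$z$, where $p$ is the
slope. Both branches satisfy the equations
\[
dy=p\,dx,\qquad\partial_p^{a-1}G=0.
\]
Since $\partial_p^aG(z)\ne0$, the second one can be solved as $p=f(x,y)$ with $f$
holomorphic. Hence, each branch is the germ of the only solution of $y'=f(x,y)$
through the given point.

For a set~$S$ of branches at one point, with $\tau$ distinct tangents, put
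$\exc_rS:=|S|-\min\{r,\tau\}$. Adding a branch to~$S$ increases this number by
$0$ or~$1$. Fix a point of~$C$, and let $S'$ and~$S''$ be the sets of non-special
branches of $C_G$ and~$C^G$ at this point. By the above, the tangents of the
branches in~$S'$ are distinct from each other and from those in~$S''$. If
$S'\ne\varnothing$, they are roots of a nonzero binary form of degree~$u$; thus,
$|S'|\le u$. It follows that
\[
\exc_{r+u}(S'\cup S'')\le\exc_rS''.
\]
Restoring the special branches and summing over all points, we obtain the
statement.
\end{proof}

\subsection{Destabilizing subsheaves}\label{s.unstable}
Till the end of this section, $n$ is a positive multiple of~$4$.

\begin{lemma}\label{lem.unstable}
Let $C$ be a curve of degree at most~$D$. Assume that $V(C)^*$ has a Higgs
subsheaf of slope greater than $n+16D/n^2$. Then there is a web~$G$ of bidegree
$(e,u)$ such that $C_G\ne\varnothing$ and
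\begin{equation}\label{eq.small}
e\le\frac{16}{n^2}\deg C_G,\qquad u\le\frac n{4D}\deg C_G.
\end{equation}
\end{lemma}

\begin{proof}
Degrees can be computed on the complement of any finite subset of~$\PP^2$; hence,
we can disregard the blow-ups and the singular points of~$C$. Then $V_i^*=E_i^*$ for
$i<n$ and, in terms of a local equation~$f$ of~$C$,
\begin{equation}\label{eq.local}
V_n^*=E_n^*+\cO\cdot(df)^n/f.
\end{equation}

Let $W$ be the given subsheaf. Replace it with $\bigoplus W_i$, where
$W_i\subset V_i^*$ is the saturation of the projection of
$W\cap(V_0^*\oplus\dots\oplus V_i^*)$. The vector fields map $V_i^*$ to~$V_{i-1}^*$,
so this is again a Higgs subsheaf. The rank is the same, and the degree does not
decrease. Let $I_i\subset S^i\cT$ be the annihilator of~$W_i$, and put
\[
w_i:=\rank W_i,\qquad w:=\sum w_i,\qquad q_i:=\deg(S^i\cT/I_i).
\]
We have $q_i\ge0$, since $\cT$ is globally generated. At the generic point
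of~$\PP^2$, the spaces~$I_i$ are the homogeneous parts of degree at most~$n$ of an
ideal in $K[X,Y]$, where $K:=\C(\PP^2)$, and $w_i$ are their codimensions.

By~\eqref{eq.local}, the quotient $W_n/(W_n\cap E_n^*)$ is a subsheaf of a line
bundle on~$C$. Let $C_1\subset C$ be its support and $D_1:=\deg C_1$. Since
$W_i\cap E_i^*=(S^i\cT/I_i)^*(n-i)$,
\[
\deg W=D_1+\sum_{i=0}^n\bigl(w_i(n-i)-q_i\bigr)\le D_1+nw-\sum_{i=0}^nq_i.
\]
Thus, the assumption on the slope implies that
\begin{equation}\label{eq.rank}
w<\frac{n^2D_1}{16D},\qquad \sum_{i=0}^nq_i<D_1;
\end{equation}
in particular, $D_1>0$.

By the first inequality, there is an index $n/4<j\le n/2$ such that
\[
w_j\le\frac{4w}n<\frac{nD_1}{4D}\le\frac n4.
\]
Then $I_j\ne0$, and the sequence $w_j,\dots,w_n$ is nonincreasing by
Lemma~\ref{lem.binary}. It drops fewer than $n/4$ times; hence, $w_{i+1}=w_i$ for
more than $n/4$ of the indices $n/2\le i<n$. By the second inequality
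in~\eqref{eq.rank}, one of these indices has $q_i<4D_1/n$. Fix this index and let
$u:=w_i<nD_1/(4D)$.

Lemma~\ref{lem.binary} gives us a form of degree~$u$ over~$K$. It spans a saturated
subsheaf $\cO(-e)\subset S^u\cT$ and, thus, defines a web~$G$ of bidegree $(e,u)$.
Away from the zeros of~$G$, multiplication by~$G$ identifies $(S^{i-u}\cT)(-e)$
with~$I_i$. Therefore,
\[
q_i=\binom{i+1}2-\binom{i-u+1}2+e(i-u+1)\ge e(i-u+1).
\]
Since $i-u+1>n/4$, we conclude that $e<16D_1/n^2$.

There remains to show that $C_1\subset C_G$. Near a generic point of a component
of~$C_1$, the sheaf~$W_n$ has a section congruent to $(df)^n/f$ modulo~$E_n^*$.
Multiplying it by~$f$, we obtain a section of $W_n\cap E_n^*$ which restricts to
$(df)^n$ on~$C_1$. Hence, along~$C_1$, each section of~$I_n$ vanishes at the
covector~$df$. As $I_n$ contains all multiples of~$G$ of degree~$n$, the same is true
of~$G$.
\end{proof}

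\subsection{The bound on the excess}

\begin{proposition}\label{prop.excess}
For any curve~$C$ of degree~$D$ and class~$c$ and any positive multiple~$n$ of~$4$,
one has
\[
\exc_{2n}C\le\frac{32D^2}{n^2}+17nD+3nc+n^4.
\]
\end{proposition}

\begin{proof}
Consider all webs~$G$ satisfying~\eqref{eq.small}; the constant $G=1$ is one of them.
Choose one with the maximal value of $\deg C_G$. Its bidegree is subject to
$e\le16D/n^2$ and $u\le n/4$. In particular, $n+1+u\le2n$, and Lemma~\ref{lem.web}
yields
\begin{equation}\label{eq.web.part}
\exc_{2n}C\le\exc_{n+1}C^G+\frac{16D^2}{n^2}+\frac n4(D+c).
\end{equation}
We can assume that $C':=C^G\ne\varnothing$. Let $V:=V(C')$.

We claim that the slopes of the Higgs subsheaves of~$V^*$ do not exceed
$\beta:=n+16D/n^2$. Otherwise, Lemma~\ref{lem.unstable} applied to~$C'$ would give us
a web~$G'$ satisfying~\eqref{eq.small} with respect to~$C'$, with
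$C'_{G'}\ne\varnothing$. Since $\deg C_{GG'}=\deg C_G+\deg C'_{G'}$, the product $GG'$
would satisfy~\eqref{eq.small} with respect to~$C$, contrary to the choice of~$G$.

Now, apply Corollary~\ref{cor.Bogomolov} with this value of~$\beta$ and with
$\alpha=n$, see Proposition~\ref{prop.ch}. Since $\rank V=\binom{n+2}2\le n^2$, we get
\[
2\ch_2V\le(\beta-n)\deg C'+n^3\beta\le\frac{16D^2}{n^2}+16nD+n^4.
\]
On the other hand, $\exc_{n+1}C'\le2\ch_2V+2nc$ by Proposition~\ref{prop.ch}.
Together with~\eqref{eq.web.part}, these inequalities imply the statement.
\end{proof}

\section{Counting the lines}\label{S.proofs}

Proposition~\ref{prop.excess} is applied twice. For small~$k$, we regard the
tangents as multiple points of the dual curve. For large~$k$, we add them to the
curve and count the self-tangencies of the union.

\subsection{Proof of Theorem~\ref{th.class}}\label{proof.class}
The linear components of~$B$ contribute to neither~$d^*$ nor $t(\ell)$. Thus, we
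assume that there are none and that $B\ne\varnothing$, so that $d^*\ge2$. Let $N$ be
the number of lines with $t(\ell)\ge k$. These lines are the points at which $B^*$
has at least $k$ branches.

\subsubsection{The case $k^3\le8d^*$}\label{ss.small}
If $k<16$, it suffices to recall that $B^*$ has at most $(d^*)^2/2$ singular
points. Otherwise, let $n:=4\lfloor k/16\rfloor$, so that $k/8\le n\le k/4$. Then
$\exc_{2n}B^*\ge Nk/2$, and Proposition~\ref{prop.excess} gives us
\[
N\lesssim\frac{(d^*)^2}{k^3}+d^*+d+k^3\lesssim\frac{(d^*)^2}{k^3}+d.
\]

\subsubsection{The case $k^3>8d^*$}\label{ss.large}
Applying the previous case to the smaller integer $\lceil(d^*)^{1/3}\rceil$ instead
of~$k$, we see that $N\lesssim d^*+d$. If $d^*\le d$ or $N\le d$, the proof is
complete. Hence, we can assume that $d\le N\lesssim d^*$.

Let $C$ be the union of~$B$ and the $N$ lines. It has degree $D\le2N$ and
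class~$d^*$. If $j$ branches of~$B$ at a point~$x$ are tangent to one of the lines,
then $j+1$ branches of~$C$ at~$x$ have this tangent. Therefore, for any~$n$,
\begin{equation}\label{eq.union}
\exc_{2n}C\ge\sum_{x\in C}(b_x-\tau_x)\ge Nk.
\end{equation}
Take $n:=4\lceil(N^2/d^*)^{1/3}\rceil$. Then $D^2\lesssim n^3d^*$, $D\lesssim d^*$,
and $n^3\lesssim d^*$; thus, each of the four terms in
Proposition~\ref{prop.excess} is $O(nd^*)$. It follows that
\[
Nk\lesssim nd^*\lesssim d^*+(Nd^*)^{2/3},
\]
i.e., $N\lesssim d^*/k+(d^*)^2/k^3$.
\qed

\subsection{Proof of Addendum~\ref{ad.curves}}\label{proof.ad}
In this proof, the implied constants depend on~$q$. Take any $N$ curves as in the
statement, where $d\le N\le d^2$, and let $C$ be their union with~$B$. The degree
of~$C$ is $O(N)$, its class is $O(d^2)$, and~\eqref{eq.union} still holds. Letting
$n:=4\lceil(N/d)^{2/3}\rceil$ and arguing as in \S\ref{ss.large}, we get
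$Nk\lesssim nd^2$. Thus, $N\le K_qd^4/k^3$ for a certain constant $K_q\ge q^3$.

If $k^3>K_qd^2$, this inequality rules out $N=d^2$. Hence, the total number of curves
is less than~$d^2$, and it does not exceed $\max\{d,K_qd^4/k^3\}$. If there is at
least one curve, then $k\le qd$, and the maximum is the second number.
\qed

\subsection{Proof of Theorem~\ref{th.main}: the upper bound}\label{proof.main}
Let $B$ be a curve of degree~$d$, and let $B^*$ be the dual of the union of its
nonlinear components. Call $m_x-1$ the \emph{weight} of a point $x\in B$. By
B\'ezout's theorem, the defect of a line $\ell\not\subset B$ splits as
\[
\delta(\ell)=t(\ell)+\iota(\ell)+\omega(\ell),
\]
where $\iota(\ell):=\sum(m_b^*-1)$, the sum running over the branches tangent
to~$\ell$, and $\omega(\ell)$ is the sum of the weights of the points of $\ell\cap B$
with one maximal term omitted.

If $\delta(\ell)\ge2$, then $\ell$ is a singular point of~$B^*$ or it passes through
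two singular points of~$B$. By~\eqref{eq.polar}, there are $O(d^4)$ such lines. Thus,
we can assume that $k\ge8$. If $\delta(\ell)\ge k$, then
\[
t(\ell)\ge k/4,\qquad\text{or}\qquad\iota(\ell)\ge k/4,
\qquad\text{or}\qquad\omega(\ell)\ge k/2.
\]
Note that $d\le d^2/k\le d^4/k^3$. Hence, the first two possibilities occur for
$O(d^4/k^3)$ lines, by Theorem~\ref{th.class} and~\eqref{eq.flex}, respectively.

Consider the last possibility. By~\eqref{eq.polar}, the sum of the squares of all
weights is at most~$d^2$. In particular, only $O(d^4/k^4)$ lines contain two points
of weight at least $k/16$, and we disregard these lines. For $j\ge0$, let
\[
S_j:=\{x\in B\mid2^j\le m_x-1<2^{j+1}\},\qquad |S_j|\le4^{-j}d^2.
\]
For each remaining line~$\ell$, we have
\[
\frac k2\le\omega(\ell)\le\sum_{2^j<k/16}2^{j+1}|\ell\cap S_j|.
\]
The terms with $|\ell\cap S_j|=1$ add up to less than $k/4$. Since
$\sum_{j\ge0}2^{-j/4}<7$, there is an index~$j$ such that
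\[
|\ell\cap S_j|\ge\max\bigl\{2,\ 2^{-5j/4}k/56\bigr\}.
\]
By Theorem~\ref{th.ST}, the number of lines with this property, for a fixed~$j$, is
\[
O\bigl(2^{-j/4}d^4/k^3+2^{-3j/4}d^2/k\bigr).
\]
The sum over all~$j$ is $O(d^4/k^3)$.
\qed

\subsection{Proof of Theorem~\ref{th.main}: the lower bound}\label{proof.sharp}
Let $s:=\lfloor(d-1)/2\rfloor$. If $2k>s$, then $d^4/k^3\lesssim d$, and we take the
Fermat curve $x^d+y^d+z^d=0$. It has $3d$ lines meeting it at a single point, and
each of them has defect $d-1\ge k$.

Assume that $2k\le s$. Let $P:=\prod_{i=1}^s(x-iz)$ and $Q:=\prod_{i=1}^s(y-iz)$, and
consider the curve
\[
B\colon\quad f_0P^2+f_1PQ+f_2Q^2=0,
\]
where $f_0,f_1,f_2$ are generic forms of degree $d-2s\ge1$. The base locus of this
linear system is the grid $\{1,\dots,s\}^2$, and the system is not composed with a
pencil. By Bertini's theorem, $B$ is irreducible and smooth away from the grid. At
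each point of the grid, $P$ and~$Q$ are local coordinates and $f_1^2\ne4f_0f_2$, so
that $B$ has a node. Hence, any line through $k+1$ points of the grid has defect at
least~$k$.

These lines are counted as in the well-known example of P.~Erd\H{o}s. Let
$r:=\lfloor s/(2k)\rfloor\ge1$. There are $\gtrsim r^2$ primitive integral vectors
$v=(v_1,v_2)$ with $r/2<v_1\le r$ and $1\le v_2\le r$. For each such vector and each
point $p\in\{1,\dots,\lceil s/2\rceil\}^2$, the points $p,p+v,\dots,p+kv$ are in the
grid. A line parallel to~$v$ contains at most $2s/r+1\lesssim k$ points of the grid.
Thus, we obtain $\gtrsim r^2s^2/k\gtrsim d^4/k^3$ distinct lines.
\qed

\end{document}
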